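\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{Prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}

\begin{document}

\title[Smooth joinings of Anosov flows]{Disintegration, toral subquotients and arithmeticity for smooth joinings of Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the smooth invariant relations between Anosov flows of arbitrary dimension. A compact invariant submanifold of a product of such flows, with a dense orbit and projecting onto each factor, is cut out by binary relations unless one of the flows has a subquotient made of flat tori, on which it acts affinely. For mixing flows, pairwise independence always implies independence.

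For contact flows, all such relations come from common finite covers. For the geodesic flow of a closed negatively curved manifold there are finitely many in each arity, up to time shifts, unless the manifold is an arithmetic locally symmetric space.
\end{abstract}

\maketitle

The trichotomy of Hrushovski and Sokolovi\'c \cite{HS} sorts minimal algebraic differential equations into three kinds: those governed by a field, those governed by an abelian group, and the \emph{disintegrated} ones, whose solutions satisfy only binary relations. Jaoui \cite{Ja} proved that a real algebraic vector field in dimension three is generically disintegrated if its flow is mixing and Anosov on a compact component of the real locus. The hypothesis is dynamical, but the proof goes through differentially closed fields.

This suggests two questions. Is disintegration a consequence of hyperbolicity itself, in every dimension and with no algebraic structure? And how many binary relations can there be? For differential equations the second question is the problem of $\omega$-categoricity, and for the uniformizing equations of Fuchsian groups the answer depends on arithmeticity \cite{FS,CFN}. This article treats both questions for smooth relations: the first for all Anosov flows, the second for geodesic flows. \\

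\textbf{Smooth joinings.} Manifolds, flows and maps are $C^\infty$ unless stated otherwise, and Anosov flows live on compact connected manifolds. All flows are denoted by $\phi_t$.

A \emph{smooth joining} of Anosov flows $M_1,\dots,M_r$ is a compact connected manifold $Z$, with a flow having a dense forward orbit, and an equivariant immersion
$$p=(p_1,\dots,p_r):Z\longrightarrow M_1\times\dots\times M_r$$
such that each $p_i$ is onto. Let $\pi_{ij}$ be the projection of the product to $M_i\times M_j$, and put $p_{ij}=\pi_{ij}\circ p$. In analogy with \cite{Ja}, we call $Z$ \emph{disintegrated} if each point of some dense open subset has a neighborhood $\Omega$ such that $p(\Omega)$ is open in
$$\bigcap_{i<j}\pi_{ij}^{-1}\big(p_{ij}(\Omega)\big).$$

\textbf{Toral subquotients.} Mixing does not imply disintegration in general. Take two hyperbolic automorphisms of $\mathbb T^2$, acting on variables $x$ and $y$, and suspend their product under a roof function of $x$ alone which is not cohomologous to a constant. The result is a mixing Anosov flow of dimension five, fibered in tori over a flow of dimension three. The triples of points of a common fiber with $y_1+y_2+y_3=0$ form a smooth joining which is not disintegrated. Our first theorem says that this is the only mechanism.

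A \emph{toral subquotient} of an Anosov flow $M$ consists of:
\begin{itemize}
\item two flow-invariant $C^0$ foliations $\mathcal G\subset\F$ of a finite connected cover $\hat M$ of $M$, with compact leaves and finite holonomy groups;
\item for each leaf $L$ of $\F$, a structure of compact flat orbifold $\R^d/\Gamma_L$ on $L/\mathcal G$, with $d\geq1$, such that the flow induces affine maps between these orbifolds.
\end{itemize}
We require that the foliations and the affine charts be $C^\infty$ on a dense invariant open subset of $\hat M$. This is a strong condition: at every periodic orbit of that subset, the linearized return map has $d$ eigenvalues which are algebraic units.

\begin{thmx}\label{A}
If a smooth joining of Anosov flows $M_1,\dots,M_r$ is not disintegrated, then one of the $M_i$ has a toral subquotient.
\end{thmx}

No invariant volume, pinching, or regularity of the stable bundles is assumed. Of the three cases of the trichotomy, the field disappears and the groups are tori.

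\begin{corx}\label{B}
Let $Z$ be a smooth joining of mixing Anosov flows $M_1,\dots,M_r$.
\begin{itemize}
\item[(i)] If $p_{ij}:Z\to M_i\times M_j$ is onto for all $i\neq j$, then $p$ is onto.
\item[(ii)] If each $M_i$ has a one-dimensional strong stable or strong unstable bundle, for instance if $\dim M_i\leq4$, then $Z$ is disintegrated.
\end{itemize}
\end{corx}

The example above shows that the bound on the dimension in (ii) is sharp. \\

\textbf{Contact flows and geodesic flows.} For Reeb flows, all joinings can be listed.

\begin{thmx}\label{C}
Let $Z$ be a smooth joining of contact Anosov flows $M_1,\dots,M_r$. There are a partition of $\{1,\dots,r\}$ and, for each block $b$, a flow $M_b$ with equivariant finite coverings $M_b\to M_i$ for $i\in b$, such that $p$ is the composition of a finite covering $Z\to\prod_bM_b$ with the induced map $\prod_b M_b\to\prod_iM_i$.
\end{thmx}

It remains to count the blocks. A \emph{self-correspondence} of $M$ is the image in $M\times M$ of a pair of equivariant finite coverings $\hat M\to M$, with $\hat M$ connected. Two of them are \emph{equivalent} if they differ by a time shift $\mathrm{id}\times\phi_s$.

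\begin{thmx}\label{D}
Let $N$ be a closed connected Riemannian manifold of negative sectional curvature and dimension at least $2$, and let $SN$ carry the geodesic flow. Then $SN$ has infinitely many inequivalent self-correspondences if and only if $N$ is an arithmetic locally symmetric space.

For every other $N$ and every $r$, the smooth joinings of $r$ copies of $SN$ have finitely many images in $(SN)^r$, up to time shifts of the coordinates.
\end{thmx}

For correspondences induced by local isometries, this follows from Eberlein's theorem on non-discrete isometry groups (see \cite{FW}) and Margulis' commensurator criterion; see Hanson \cite{Han} for a recent version, and \cite{FFL} for a related finiteness theorem. That case does not give Theorem \ref{D}, because it is not known in general whether a conjugacy of geodesic flows comes from an isometry. \\

\textbf{Method and earlier work.} As in \cite{Ja}, relations are studied through invariant foliations. We prove that the foliations attached to a joining are closed under sums and intersections. This is a form of one-basedness, and the use of jets to obtain it follows Pillay and Ziegler \cite{PZ}, with Lyapunov exponents in place of differential algebra. A non-binary relation then produces an invariant three-web, whose Chern connection \cite{Ch} turns out to be flat. This step plays the part of the theorem of Hrushovski and Pillay \cite{HP} that one-based groups are virtually abelian. The use of exponents to make invariant tensors vanish is familiar from \cite{Ka,BFL}, and we cross singular sets with conjugating homeomorphisms in the sense of \cite[Chapter 7]{Ru}. Theorem \ref{D} rests on an a priori estimate for smooth conjugacies.

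Invariant submanifolds of a single Anosov system were studied by Ma\~n\'e \cite{Mane} and Zeghib \cite{Ze}. Theorem \ref{C} has the shape of Ratner's theorem on products of horocycle flows \cite{Ra}.

Two limits of the results should be stated. They concern compact non-singular relations with a dense orbit, so they do not formally contain the theorem of \cite{Ja}, which covers singular and complex subvarieties in dimension three. Also, we do not know whether the subquotient in Theorem \ref{A} is smooth everywhere. \\

\textbf{Organization of the article.} Section 1 describes the dynamics on a joining. Section 2 constructs the lattice of invariant foliations, and Section 3 studies its three-webs. Section 4 makes these constructions global and proves Theorem \ref{A} and Corollary \ref{B}. Section 5, which uses only Section 1, proves Theorems \ref{C} and \ref{D}.

\tableofcontents

\section{Dynamics on a smooth joining}

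In Sections 1 to 4 we fix a smooth joining $Z$ of $M_1,\dots,M_r$. The points of $Z$ with dense forward and backward orbits form a residual set. A non-empty $\phi$-invariant open set contains all of them, so it is dense, and every continuous $\phi$-invariant function on it is constant.

\subsection{The hyperbolic splitting}

Let $\psi$ be the product action of $\R^r$ on $\prod M_i$. The tangent bundle of the product splits as $\mathbf E^s\oplus\mathbf E^0\oplus\mathbf E^u$, where $\mathbf E^0$ is the trivial bundle $\R^r$ tangent to $\psi$. We regard $TZ$ as a subbundle of its pull-back.

\begin{lem}\label{split}
Let $F$ be a continuous $\phi$-invariant subbundle of $TZ$ over a non-empty $\phi$-invariant open set. Then $F$ is the direct sum of the continuous subbundles $F\cap\mathbf E^s$, $F\cap\mathbf E^0$ and $F\cap\mathbf E^u$, and $F\cap\mathbf E^0$ is a constant subspace of $\R^r$.
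\end{lem}

\begin{proof}
Let $z$ have a dense forward orbit. Write $F_z=(F_z\cap\mathbf E^s)\oplus F'\oplus F''$, where the first two terms add up to $F_z\cap(\mathbf E^s\oplus\mathbf E^0)$. As $t\to+\infty$, the space $d\phi_tF'$ approaches $\mathbf E^0$ and $d\phi_tF''$ approaches $\mathbf E^u$. Hence every limit of $d\phi_tF_z$ splits, and every fiber of $F$ is such a limit. The dimensions of the three intersections are upper semicontinuous with constant sum, so they are continuous. They are invariant, hence constant. For the same reason the subspace $F\cap\mathbf E^0$ of $\R^r$ is constant.
\end{proof}

In particular $TZ=E^s\oplus E^0\oplus E^u$, where $E^0$ is given by a subspace $\fa\subset\R^r$ containing $(1,\dots,1)$. The constant vector fields from $\fa$ define an action $\psi$ of $\fa$ on $Z$. From now on, \emph{invariant} means invariant under this action.

The map $f=\phi_1$ is normally hyperbolic along the orbits of $\psi$. By \cite{HPS}, the bundles $E^s$ and $E^u$ are tangent to continuous foliations $W^s$ and $W^u$ with uniformly smooth leaves. Their saturations under $\psi$ are foliations $W^{cs}$ and $W^{cu}$, and there is a local product structure. Each $p_i$ sends the leaves of these four foliations into leaves of the corresponding foliations of $M_i$.

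\begin{lem}\label{dense}
Every leaf of $W^{cu}$ and of $W^{cs}$ is dense in $Z$.
\end{lem}

\begin{proof}
The closure $K$ of a leaf of $W^{cu}$ is invariant and saturated by $W^{cu}$. The local stable leaves of its points fill a neighborhood of $K$, and forward orbits in this neighborhood converge to $K$. One of them is dense, so $K=Z$. Reverse time for $W^{cs}$.
\end{proof}

\begin{lem}\label{gibbs}
For $*\in\{s,u\}$, there is an $f$-invariant probability measure $\mu^*$ of full support whose conditional measures on the plaques of $W^*$ are equivalent to Lebesgue measure.
\end{lem}

\begin{proof}
Pesin and Sinai \cite{PS} construct an $f$-invariant measure $\nu$ with such conditional measures along $W^u$, whose support is saturated by $W^u$ (see also \cite[\S11.2]{BDV}). Put $\mu^u=\sum_{j\geq1}2^{-j}(\psi_{a_j})_*\nu$ for a dense sequence $(a_j)$ in $\fa$. Its support is saturated by $W^{cu}$, so it is $Z$. Reverse time for $\mu^s$.
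\end{proof}

\subsection{Local homogeneity}

We do not know that the maps $p_i$ and $p_{ij}$ have constant rank. The next lemma shows that their singularities are topologically invisible.

Let $\HH$ be the pseudogroup of homeomorphisms $H$ between open subsets of $Z$ such that, locally and for each $i$, one has $p_i(Hx)=p_i(Hy)$ if and only if $p_i(x)=p_i(y)$. It contains the maps $\psi_a$.

\begin{lem}\label{homog}
Every orbit of $\HH$ is dense.
\end{lem}

\begin{proof}
Near $z\in Z$, use the product chart
$$\kappa_z:W^u_{loc}(z)\times W^s_{loc}(z)\times\fa\longrightarrow Z,\qquad(x,y,a)\mapsto\psi_a\big(W^s_{loc}(x)\cap W^{cu}_{loc}(y)\big).$$
In this chart and the analogous chart of $M_i$, the map $p_i$ reads $(x,y,a)\mapsto(p_ix,p_iy,a_i)$.

By Lemma \ref{dense} and the local product structure, $W^{cs}(z)\cap W^{cu}(z)$ is dense. Let $z'$ belong to it. Holonomy along a path in $W^{cs}(z)$ gives a germ $H^u:W^u_{loc}(z)\to W^u_{loc}(z')$. The map $p_i$ intertwines $H^u$ with the holonomy along the image path in $M_i$, which is injective. Hence $H^u$ and its inverse preserve the relation $p_ix=p_ix'$. Define $H^s$ in the same way. Then $\kappa_{z'}\circ(H^u\times H^s\times\mathrm{id})\circ\kappa_z^{-1}$ belongs to $\HH$ and sends $z$ to $z'$.
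\end{proof}

\section{The lattice of invariant foliations}

In this section and the next, we work on a non-empty invariant open set $Z^\circ$. We shrink it finitely many times, without further comment, so that the sums and intersections of invariant subbundles that we meet have constant rank. By Sard's theorem we may assume that each $p_i$ is a submersion on $Z^\circ$. Put
$$U_i=p_i^*T^*M_i\subset T^*Z^\circ.$$
For a subbundle $A\subset T^*Z^\circ$, we write $A^\perp\subset TZ^\circ$ for its annihilator. If $A^\perp$ is integrable, we call $A$ \emph{integrable} and write $\F_A$ for the foliation.

\subsection{The Lyapunov operator}

Let $J$ be the bundle of $2$-jets of functions on $Z$ vanishing at the base point. Its fibers are algebras without unit. The map $f$ acts on $TZ$, $T^*Z$ and $J$, on their tensor products, and on the invariant subquotients of these bundles.

Let $\mu$ be $\mu^s$ or $\mu^u$. By Oseledets' theorem, almost every fiber of such a bundle is the direct sum of the spaces on which $\frac1n\log\|f_*^nx\|$ tends to a given number $\lambda$ as $n\to\pm\infty$. Let $\Lambda$ be the operator that acts on each of these spaces by its $\lambda$. It is positive on $E^u$ and negative on $E^s$. Almost everywhere:
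\begin{itemize}
\item[(L1)] an invariant subbundle is stable under $\Lambda$;
\item[(L2)] an invariant multilinear map $S$ satisfies $\Lambda S(x_1,\dots,x_k)=\sum_jS(x_1,\dots,\Lambda x_j,\dots,x_k)$.
\end{itemize}
For (L1), apply Oseledets' theorem to the subbundle. For (L2), note that $S$ is an invariant section of a tensor bundle, so it has exponent zero by Poincar\'e recurrence. In particular $\Lambda$ is a derivation of $J$. The exponents on $E^u$ are all positive and those on $E^s$ all negative, so (L2) also gives:
\begin{itemize}
\item[(L3)] if $S(\xi_1,\dots,\xi_k)$, with $k\geq1$, is an invariant tensor with values in homomorphisms between two of our bundles, whose arguments lie in an invariant subbundle of $E^u$ or of $E^s$, then $S$ vanishes at almost every point where all its values commute with $\Lambda$.
\end{itemize}

By Lemma \ref{gibbs}, for $\mu^*$-almost every $z\in Z^\circ$ these statements hold at Lebesgue-almost every point of a small plaque $P$ of $W^*$ through $z$. We call such plaques \emph{typical}, and allow ourselves to discard further sets of measure zero. The typical plaques of each kind have dense union. If $A$ is invariant and integrable, then by Lemma \ref{split} the foliation $\F_A$ induces a smooth foliation $\F_A|_P$ of $P$, tangent to $A^\perp\cap E^*$.

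\subsection{Graded foliations}

For $A$ integrable, let $J_A\subset J$ be the bundle of jets of local first integrals of $\F_A$. In a foliation chart, $J_A$ is pulled back from the transversal. This defines a flat connection on $J_A$ along $\F_A$, which induces the Bott connection on the quotient $A$.

\begin{defn}
An invariant integrable subbundle $A$ is \emph{graded} if, on every typical stable or unstable plaque $P$, the operator $\Lambda$ of $J_A$ agrees almost everywhere with a measurable section which is parallel along the plaques of $\F_A|_P$.
\end{defn}

Each $U_i$ is graded. Indeed, $J_{U_i}$ is the pull-back of the jet bundle of $M_i$. By (L2), its Lyapunov operator at $z$ is the pull-back of the Lyapunov operator at $p_i(z)$, which depends only on that point.

\begin{Prop}\label{parallel}
Let $A$ be graded. Every smooth invariant subbundle $K$ of $J_A$, or of $A$, is parallel along $\F_A$.
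\end{Prop}

\begin{proof}
By taking preimages we may assume $K\subset J_A$. For $\xi\in A^\perp$, let $S(\xi)\in\mathrm{Hom}(K,J_A/K)$ be the derivative of $K$ in the direction $\xi$. This is an invariant tensor. By Lemma \ref{split}, it suffices to show that it vanishes on $A^\perp\cap E^0$, $A^\perp\cap E^u$ and $A^\perp\cap E^s$.

A vector of $A^\perp\cap E^0$ extends to a constant vector field $\xi\in\fa$ tangent to $\F_A$. Its flow acts on $J_A$ by parallel transport and preserves $K$. So $S(\xi)=0$.

Let $P$ be a typical unstable plaque. On almost every plaque $P'$ of $\F_A|_P$, the operator $\Lambda$ is almost everywhere equal to a constant in a parallel trivialization. By (L1) this constant operator preserves almost every fiber of $K|_{P'}$, hence every fiber. Differentiating, we find that $S(\xi)$ commutes with $\Lambda$ for all $\xi$ tangent to $P'$. By (L3), $S$ vanishes on $A^\perp\cap E^u$ at a dense set of points, hence everywhere. The stable case is the same.
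\end{proof}

\subsection{One-basedness}

\begin{Prop}\label{lattice}
If $A$ and $B$ are graded, then $A+B$ and $A\cap B$ are integrable and graded. Moreover, there are local coordinates $(w,a,b,e)$ in which
\begin{equation}\label{coord}
A=\langle dw,da\rangle,\qquad B=\langle dw,db\rangle,\qquad A\cap B=\langle dw\rangle .
\end{equation}
\end{Prop}

\begin{proof}
The sum is integrable, since $(A+B)^\perp=A^\perp\cap B^\perp$. The algebra $J_{A+B}$ is generated by $J_A$ and $J_B$, and $\Lambda$ is a derivation. So $\Lambda$ is determined on $J_{A+B}$ by its restrictions to these two subbundles. Both restrictions are parallel along $\F_{A+B}|_P$. Hence $A+B$ is graded.

By Proposition \ref{parallel}, $A\cap B$ is parallel along $\F_A$ and along $\F_B$. This means that $\iota_\xi d\eta\in A\cap B$ for every section $\eta$ of $A\cap B$ and every $\xi$ in $A^\perp$ or in $B^\perp$. These vectors span $(A\cap B)^\perp$, so $A\cap B$ is integrable by Frobenius' theorem. To get \eqref{coord}, complete a system $w$ of first integrals of $\F_{A\cap B}$ to systems $(w,a)$ for $\F_A$ and $(w,b)$ for $\F_B$. The differentials of $w,a,b$ are independent.

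Trivialize $J_{A\cap B}$ using the coordinates $w$. On a typical plaque $P$, the matrix of $\Lambda$ is almost everywhere constant along $\F_A|_P$ and along $\F_B|_P$. By Lemma \ref{split}, these two foliations span the tangent bundle of $\F_{A\cap B}|_P$. So any bounded measurable function of the matrix has zero distributional derivative along $\F_{A\cap B}|_P$. Hence $A\cap B$ is graded.
\end{proof}

Let $\LL$ be the lattice generated by $U_1,\dots,U_r$ under sums and intersections. All its elements are graded.

\begin{lem}\label{distrib}
If $Z$ is not disintegrated, there are an index $i$ and $Y,Y'\in\LL$ such that
$$U_i\cap(Y+Y')\neq U_i\cap Y+U_i\cap Y'.$$
\end{lem}

\begin{proof}
Otherwise $U_k\cap\sum_{j<k}U_j=\sum_{j<k}U_k\cap U_j$ for every $k$. The conormal space of $Z$ in $\prod M_i$ is the space of relations $u_1+\dots+u_r=0$ with $u_j\in U_j$. Subtracting relations with two terms, we can cancel $u_r$, then $u_{r-1}$, and so on. So the conormal space is spanned by relations with two terms.

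Let $\Omega$ be a small open set on which all the $p_{ij}$ have constant rank. The relations with two terms form the conormal spaces of the submanifolds $p_{ij}(\Omega)$. By the implicit function theorem, the equations of these submanifolds cut out $p(\Omega)$ near each of its points. Thus $Z$ is disintegrated.
\end{proof}

\section{Invariant three-webs}

A failure of distributivity in $\LL$ produces a three-web. We show that this web is locally given by a linear equation, and we transfer the resulting affine structure to a single $M_i$.

\subsection{Flatness}

A \emph{diamond} is a family $D\subsetneq A,B,C\subsetneq E$ in $\LL$ such that any two of $A,B,C$ have intersection $D$ and sum $E$. Put $d=\mathrm{rank}(A/D)$.

\begin{Prop}\label{web}
Given a diamond, there are, near each point of $Z^\circ$, smooth maps $h_A,h_B,h_C$ to $\R^d$ with the following property. On each plaque of $\F_D$ they are submersions defining $\F_A,\F_B,\F_C$ respectively, and
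\begin{equation}\label{abel}
h_A+h_B+h_C=0.
\end{equation}
\end{Prop}

\begin{proof}
Let $\V$ be the quotient of $D^\perp/A^\perp\oplus D^\perp/B^\perp\oplus D^\perp/C^\perp$ by the diagonal image of $D^\perp$. Each of the three summands maps isomorphically onto $\V$. This gives three $\V$-valued $1$-forms $\omega_A,\omega_B,\omega_C$ on the leaves of $\F_D$, with kernels $A^\perp,B^\perp,C^\perp$ and with sum zero. It also gives three Bott connections $\nabla^A,\nabla^B,\nabla^C$ on $\V$, along $\F_A,\F_B,\F_C$ respectively. They agree along $\F_E$, where each is the Lie derivative.

Let $\nabla$ be the connection along $\F_D$ that equals $\nabla^A$ on $A^\perp$ and $\nabla^B$ on $B^\perp$. Let $R$ be its curvature, and put $S(\xi)=\nabla_\xi-\nabla^C_\xi$ for $\xi\in C^\perp$. Both are invariant tensors with values in $\mathrm{End}(\V)$.

\emph{Step 1: neutral directions.} A constant field $\xi\in\fa$ tangent to $\F_D$ is the sum of constant fields tangent to $\F_A$ and to $\F_B$. So $\nabla_\xi$ is the Lie derivative along $\xi$. If $\xi\in C^\perp$, the same is true of $\nabla^C_\xi$, so $S(\xi)=0$. Since the flow of $\xi$ preserves $\nabla$, we also have $R(\xi,\cdot)=0$.

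\emph{Step 2: hyperbolic directions.} Let $P$ be a typical unstable plaque. Almost every plaque $P'$ of $\F_D|_P$ has the following property: the operator $\Lambda$ of $\V$ agrees almost everywhere on $P'$ with a $\nabla^A$-parallel section, and likewise for $B$ and $C$.

Choose coordinates $(a,b,e)$ on $P'$ in which $\F_A$ and $\F_B$ are given by $a=\mathrm{const}$ and $b=\mathrm{const}$. In frames parallel for $\nabla^A$ and $\nabla^B$, the matrices of $\Lambda$ are functions $\Lambda_A(a)$ and $\Lambda_B(b)$. They satisfy $\Lambda_A(a)=g(a,b,e)\Lambda_B(b)g(a,b,e)^{-1}$ almost everywhere, where $g$ is smooth. Fixing a suitable $(b,e)$, we see that $\Lambda$ agrees almost everywhere with a smooth section. This section is parallel on $P'$ for $\nabla$ and for $\nabla^C$.

Hence $S(\xi)$ and $R(\xi,\eta)$ commute with $\Lambda$ when $\xi,\eta$ are tangent to $P'$. By (L3) and continuity, they vanish on $Z^\circ$ whenever their arguments all lie in $E^u$. The same holds for $E^s$. With Step 1, this gives $S=0$.

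\emph{Step 3: torsion.} By the definition of the Bott connection, $d^\nabla\omega_A(\xi,\cdot)=0$ for $\xi\in A^\perp$, and likewise for $B$. Since $S=0$, the same holds for $C$. Take $\xi\in B^\perp$ and $\eta\in C^\perp$. Then
$$d^\nabla\omega_A(\xi,\eta)=-d^\nabla\omega_B(\xi,\eta)-d^\nabla\omega_C(\xi,\eta)=0.$$
Each of $B^\perp$ and $C^\perp$ spans $D^\perp$ modulo $A^\perp$, so $d^\nabla\omega_A=0$. In the same way $d^\nabla\omega_B=0$.

\emph{Step 4: curvature.} Bott connections are flat, so $R$ vanishes on $A^\perp\times A^\perp$ and on $B^\perp\times B^\perp$. It is therefore determined by the trilinear map
$$\rho(x,y,z)=R(\xi,\eta)z,\qquad \xi\in B^\perp,\ \eta\in A^\perp,\ x=\omega_A(\xi),\ y=\omega_B(\eta).$$
Step 3 gives $R\wedge\omega_A=R\wedge\omega_B=0$. These identities say that $\rho$ is symmetric in $(x,z)$ and in $(y,z)$. So $\rho$ is totally symmetric.

The bundle $\V$ is the sum of a stable, a neutral and an unstable part. Take $x,y,z$, each in one of these parts. Then one of them is neutral, or two are stable, or two are unstable. By symmetry and Steps 1 and 2, $\rho(x,y,z)=0$. Thus $R=0$.

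In a frame of $\V$ parallel along $\F_D$, the three forms are closed on the plaques of $\F_D$. Take primitives $h_A,h_B$ of $\omega_A,\omega_B$, and put $h_C=-h_A-h_B$.
\end{proof}

\begin{lem}\label{cauchy}
A local homeomorphism between plaques of $\F_D$ that preserves $\F_A,\F_B,\F_C$ acts on $h_A,h_B,h_C$ by three affine maps with the same linear part.
\end{lem}

\begin{proof}
After translations, it acts by continuous germs $k_A,k_B,k_C$ fixing $0$, and \eqref{abel} gives $k_A(x)+k_B(y)+k_C(-x-y)=0$. Setting $y=0$ and then $x=0$, we get $k_A(x)=k_B(x)=-k_C(-x)$. This germ is additive and continuous, hence linear.
\end{proof}

In particular, the maps $h_A$ define an invariant affine structure transverse to $\F_A$ in each leaf of $\F_D$.

\subsection{Descent to one factor}\label{descent}

Suppose that $Y,Y'\in\LL$ satisfy
$$X_0:=U_i\cap Y+U_i\cap Y'\ \subsetneq\ X_1:=U_i\cap(Y+Y').$$
Put $D=X_0+Y\cap Y'$ and
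$$A=X_1+D,\quad B=Y\cap(U_i+Y')+D,\quad C=Y'\cap(U_i+Y)+D,\quad E=A+B.$$
This is a diamond, and $X_1\cap D=X_0$. Indeed, a triple of subspaces of a vector space is a direct sum of triples of subspaces of a line and of triples of distinct lines in a plane. On summands of the first kind, $X_0=X_1$ and $A=B=C=D$. On summands of the second kind, $X_0=D=0$ and $X_1=A$, $B$, $C$ are the three lines.

\begin{Prop}\label{affine}
In each leaf of $\F_{X_0}$ there is an invariant affine structure transverse to $\F_{X_1}$, whose charts restrict to the charts $h_A$ on the plaques of $\F_D$. It is smooth on $Z^\circ$.
\end{Prop}

\begin{proof}
Choose coordinates \eqref{coord} with $X_1=\langle dw,da\rangle$ and $D=\langle dw,db\rangle$. For each $(w,b)$, the map $h_A$ defines an affine structure on the space of the variable $a$. We must show that it does not depend on $b$.

Let $K\subset J_{X_1}$ consist of the jets of those functions of $(w,a)$ whose restriction to the plaque of $\F_D$ has zero Hessian at the base point, in the affine coordinates $h_A$. This is a smooth invariant subbundle, and its fiber at $(w,a,b,e)$ determines the Christoffel symbols of the affine structure at that point. By Proposition \ref{parallel}, $K$ depends only on $(w,a)$.
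\end{proof}

\section{Toral subquotients}

We now extend the foliations and the affine structure from $Z^\circ$ to $Z$, and show that the leaves are compact.

\subsection{Extension across the singular set}

\begin{lem}\label{extend}
For each $A\in\LL$, the foliation $\F_A$ extends to an $\HH$-invariant $C^0$ foliation of $Z$. The extension of $\F_{U_i}$ has the local level sets of $p_i$ as plaques. The coordinates \eqref{coord}, the maps of Proposition \ref{web} and the charts of Proposition \ref{affine} exist near every point of $Z$ as continuous maps, and the affine structures are $\HH$-invariant.
\end{lem}

\begin{proof}
An element of $\HH$ between open subsets of $Z^\circ$ preserves each $\F_{U_i}$ by definition. Suppose that it preserves $\F_A$ and $\F_B$. Locally, the plaques of $\F_{A+B}$ are the intersections of their plaques. By \eqref{coord}, a plaque of $\F_{A\cap B}$ is the union of the plaques of $\F_A$ that meet a given plaque of $\F_B$. So these two foliations are preserved as well. By induction all the $\F_A$ are preserved, and by Lemma \ref{cauchy} so are the affine structures.

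By Lemma \ref{homog}, every point has a neighborhood that is sent into $Z^\circ$ by an element of $\HH$. Pull the charts back by this element. Two choices differ by an element of $\HH$ between open subsets of $Z^\circ$, so the results are compatible.
\end{proof}

\subsection{Compactness of the leaves}

We use Epstein's theorem \cite{Ep}: for a $C^0$ foliation of a compact manifold with all leaves compact, the leaf space is Hausdorff if and only if all holonomy groups are finite. In that case the leaf space is locally the quotient of a transversal by a holonomy group. The Hausdorff property means that the relation $R_\F$ of lying on the same leaf is closed. Recall also that a leaf which is a closed subset of a compact manifold is a compact submanifold.

\begin{Prop}\label{compact}
For each $A\in\LL$, the foliation $\F_A$ of $Z$ has compact leaves and finite holonomy groups. The leaf space $\hat M_i$ of $\F_{U_i}$ is a finite connected cover of $M_i$.
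\end{Prop}

\begin{proof}
The leaves of $\F_{U_i}$ are the components of the fibers of $p_i$, so they are compact. The map $p_i$ is injective on small transversals, so holonomy is trivial. By invariance of domain, $\hat M_i\to M_i$ is a local homeomorphism. Since $\hat M_i$ is compact and Hausdorff, it is a finite covering.

Suppose that the first assertion holds for $A$ and $B$. A leaf of $\F_{A+B}$ is a component of the intersection of two compact leaves, so it is compact. Its holonomy along a loop is determined by the holonomies of $\F_A$ and $\F_B$ along that loop, so its holonomy group is finite.

Let $L$ be a leaf of $\F_B$, and let $L'$ be the union of the leaves of $\F_A$ that meet $L$. The set $L'$ is compact because $R_{\F_A}$ is closed. It lies in one leaf of $\F_{A\cap B}$. By \eqref{coord}, it is the saturation of a union of local transversals to $\F_A$ in that leaf, so it is open in the leaf. Therefore $L'$ is the whole leaf. Hence the leaves of $\F_{A\cap B}$ are compact, and $R_{\F_{A\cap B}}=R_{\F_A}\circ R_{\F_B}$ is closed. Epstein's theorem applies.
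\end{proof}

\begin{Prop}\label{toral}
In the situation of \S\ref{descent}, the foliations $\F_{X_1}\subset\F_{X_0}$ define a toral subquotient of $M_i$.
\end{Prop}

\begin{proof}
Let $L$ be a leaf of $\F_{X_0}$. By Lemma \ref{extend} and Proposition \ref{compact}, $Q=L/\F_{X_1}$ is a compact connected affine orbifold. We claim that its linear holonomy is finite.

Let $L_B\subset L$ be a leaf of $\F_B$. Since $X_1+B=E$, the foliation $\F_{X_1}$ induces $\F_E$ on $L_B$, and the charts $h_A$ restrict to submersions on $L_B$. So $L_B/\F_E\to Q$ is an isomorphism in local orbifold charts. Both orbifolds are compact and connected, so this map is a finite orbifold covering.

Continue the triple $(h_A,h_B,h_C)$ along a loop in $L_B$. By Lemma \ref{cauchy}, $h_A$ and $h_B$ change by affine maps with the same linear part. The change of $h_B$ is the holonomy of $\F_B$ inside the leaf of $\F_D$, and this holonomy group is finite. Thus the linear holonomy of $Q$ is finite on a subgroup of finite index of the orbifold fundamental group. This proves the claim.

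It follows that $Q$ carries a parallel Euclidean metric. A compact Euclidean orbifold is complete, so it has the form $\R^d/\Gamma$ with $\Gamma$ crystallographic \cite[Chapter 13]{Th}. The flow belongs to $\HH$, so it induces affine maps between these orbifolds.

Finally, $X_0\subset X_1\subset U_i$. So both foliations are pulled back from $\hat M_i$, and the orbifolds $Q$ do not change when we pass to $\hat M_i$. All the data are smooth on the image of $Z^\circ$, which is open, invariant and dense.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

If $Z$ is not disintegrated, Lemma \ref{distrib} puts us in the situation of \S\ref{descent}, and Proposition \ref{toral} applies. \qed

\subsection{Proof of Corollary \ref{B}}

By Plante \cite{Pl}, a transitive Anosov flow is either mixing, with all strong stable and strong unstable leaves dense, or a suspension with constant roof function. So a finite connected cover $\hat M$ of a mixing Anosov flow is mixing. Indeed, it is transitive because its periodic points are dense, and a compact hypersurface of $\hat M$ containing a strong stable leaf would project to a set that is not dense.

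It follows that in a toral subquotient of a mixing flow, \emph{the foliation $\F$ has more than one leaf}. Otherwise $\hat M$ would factor onto a one-parameter group of affine maps of $\R^d/\Gamma$. The lift of such a group to $\R^d$ normalizes the lattice of translations in $\Gamma$, hence centralizes it, hence consists of translations. An isometric flow on a space with more than one point is not mixing.

(i) By Sard's theorem, $U_i\cap U_j=0$ for $i\neq j$. If the sum of the $U_i$ is direct, then $p(Z)$ has interior. It is compact and invariant, and a product of mixing flows is transitive, so $p$ is onto. Otherwise, renumber so that $U_1,\dots,U_k$ is a minimal family whose sum is not direct. Then $k\geq3$. Apply \S\ref{descent} with $i=1$, $Y=U_2$ and $Y'=U_3+\dots+U_k$. We get $X_0=0$ and $X_1\neq0$. So Proposition \ref{toral} gives a toral subquotient in which $\F$ has one leaf, a contradiction.

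(ii) By Theorem \ref{A}, it suffices to exclude a toral subquotient of a mixing flow with $\dim E^s=1$. Apply Lemma \ref{split} to $T\F$ on the open set where the subquotient is smooth. If $T\F$ contains the direction of the flow, then every leaf of $\F$ is flow-invariant, and there is only one leaf by transitivity. So $T\F\subset E^s\oplus E^u$.

Let $x$ be a periodic point in the smooth set. The return map induces an affine automorphism of $L/\mathcal G$, where $L$ is the leaf of $x$. Its linear part is hyperbolic and has determinant $\pm1$, so $T\F$ meets $E^s$. Hence $E^s\subset T\F$. The strong stable leaf of $x$ lies in the smooth set, so it lies in $L$. It is dense and $L$ is compact, so again there is only one leaf. \qed

\section{Contact flows and geodesic flows}

For contact flows, a dimension count replaces the theory of Sections 2 to 4. We then show that, modulo time shifts, the conjugacies between finite covers of a geodesic flow are dense in a Lie group.

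\subsection{Proof of Theorem \ref{C}}

Let $\alpha_i$ be the pull-back to $Z$ of the contact form of $M_i$, and write $\dim M_i=2m_i+1$. The form $\alpha_i$ vanishes on $E^s\oplus E^u$ and equals the $i$-th coordinate on $\fa$. Put $i$ and $j$ in the same block if $\alpha_i=\alpha_j$, and let $I_0$ be a set of representatives of the blocks. For a set of indices $I$, write $p_I=(p_i)_{i\in I}$.

If the $\alpha_i$ with $i\in I$ are linearly independent, then $p_I$ is onto. Indeed, $\fa\to\R^I$ is then onto. So the compact set $p_I(Z)$ is invariant under the flow of each factor separately, and it contains a point all of whose coordinates have dense orbits.

We claim that the $\alpha_i$ with $i\in I_0$ are independent. Otherwise take a minimal relation $\sum_{i\in I}c_i\alpha_i=0$ with $I\subset I_0$. Evaluating on the generator of the flow gives $\sum c_i=0$, so $|I|\geq3$. Differentiating the relation shows that the image of $E^s\oplus E^u$ in the sum of the contact hyperplanes of the $M_i$, $i\in I$, is isotropic for the symplectic form $\sum c_i\,d\alpha_i$. Its dimension is therefore at most $\sum_{i\in I}m_i$. On the other hand, $p_{I\setminus\{j\}}$ is onto for each $j\in I$, hence a submersion somewhere. So
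$$2\sum_{i\in I\setminus\{j\}}m_i\leq\sum_{i\in I}m_i.$$
If $m_j$ is chosen minimal, this contradicts $|I|\geq3$. The claim follows, and $p_{I_0}$ is onto.

Where $p_j$ is a submersion, $\ker dp_j=\ker\alpha_j\cap\ker d\alpha_j$, which depends only on the block of $j$. Since $p$ is an immersion, $p_{I_0}$ is a local diffeomorphism on a dense invariant open set.

Let $\sigma\geq0$ be the absolute value of the Jacobian of $p_{I_0}$, for a Riemannian volume on $Z$ and the contact volumes on the $M_i$. Then $\sigma(x)=\sigma(\phi_tx)\,\mathrm{Jac}_x(\phi_t)$. For $y\in W^s_{loc}(x)$ and $t\geq0$, the ratio $\mathrm{Jac}_y(\phi_t)/\mathrm{Jac}_x(\phi_t)$ is at least a uniform constant $c>0$. Suppose that $x$ has a dense forward orbit, so that $\sigma(x)>0$, and let $t\to\infty$ along times with $\phi_tx\to x$. We get $\sigma(y)\geq c\,\sigma(x)$. By continuity, this holds for all $x$ and all $y\in W^s_{loc}(x)$. So the zero set of $\sigma$ is saturated by $W^{cs}$, and it is empty by Lemma \ref{dense}.

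Thus $p_{I_0}$ is a finite covering, for every choice of $I_0$. All the $p_i$ are therefore submersions, and those of a block $b$ have the same kernel. Let $M_b$ be the space of connected components of their fibers. \qed

\subsection{An a priori estimate}

\begin{Prop}\label{apriori}
Let $\tilde M$ be a cover of an Anosov flow $M$. Let $\mathcal E$ be a uniformly equicontinuous family of smooth maps $\tilde M\to\tilde M$ commuting with the flow, each having bounded derivatives of every order. Then every locally uniform limit of maps of $\mathcal E$ is smooth.
\end{Prop}

\begin{proof}
Choose $T$ with $\|d\phi_{-T}|_{E^u}\|\leq\frac12$. Embed $M$ in a Euclidean space, and extend $\phi_T$ to a compactly supported smooth map $F$ of that space. For $g\in\mathcal E$, let $u$ be the composition of $g$ with the projection to $M$ and the embedding. Then
\begin{equation}\label{fixed}
u=F\circ u\circ\phi_{-T}.
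\end{equation}
Fix any $k\geq2$ with $2^{-k}\|dF\|\leq\frac12$. Let $\exp_x$ be the exponential map of the strong unstable leaf of $x$, and put
$$N_l=\sup_x\|D^l(u\circ\exp_x)(0)\|,\qquad N=\max_{1\leq l\leq k}N_l^{1/l}<\infty.$$
On balls of a fixed radius $r_0\leq1$, the changes between these charts, and the map $\phi_{-T}$ read in them, have uniformly bounded derivatives. Below, $C$ denotes constants that depend neither on $g$ nor on $\varepsilon$.

Given $0<\varepsilon<1$, choose $\delta\leq r_0$, independent of $g$, such that $u$ has oscillation at most $\varepsilon$ on leafwise balls of radius $\delta$. Suppose that $N\geq1/\delta$. Then $\|D^k(u\circ\exp_x)\|\leq CN^k$ on the ball of radius $\delta$. On the ball of radius $\varepsilon^{1/k}/N$, the Taylor polynomial of order $k-1$ of $u\circ\exp_x-u(x)$ is therefore bounded by $C\varepsilon$. Comparing norms on the space of polynomials, we get
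$$N_l\leq C\varepsilon^{1-l/k}N^l\leq C\varepsilon^{1/k}N^l\qquad(1\leq l<k).$$
If $\varepsilon$ is small, this forces $N_k=N^k$.

Differentiate \eqref{fixed} $k$ times. The term containing $D^ku$ is at most $\frac12N_k$. Every other term is at most $CN_{l_1}\cdots N_{l_m}$, where $m\geq1$, each $l_j<k$, and $\sum l_j\leq k$. Hence
$$N^k\leq\tfrac12N^k+C\varepsilon^{1/k}N^k,$$
which is false for small $\varepsilon$. So $N<1/\delta$ for all $g\in\mathcal E$.

As $k$ is arbitrarily large, a limit of maps of $\mathcal E$ is uniformly smooth along $W^u$. The same holds along $W^s$, hence along $W^{cs}$ by equivariance. Journ\'e's lemma \cite{Jo} states that a function which is uniformly smooth along two transverse foliations with uniformly smooth leaves is smooth. This completes the proof.
\end{proof}

\subsection{The commensurator of the geodesic flow}

Let $N$ be as in Theorem \ref{D}. Write $N=\Gamma\backslash\tilde N$, let $\partial$ be the sphere at infinity of $\tilde N$, and let $\iota$ be the flip $x\mapsto-x$ of $S\tilde N$. The orbits in $S\tilde N$ are the pairs of distinct points of $\partial$, and the weak leaves are obtained by fixing one endpoint.

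Let $\mathcal C$ be the group of diffeomorphisms of $S\tilde N$ that commute with the flow and conjugate some finite-index subgroup of $\Gamma$ onto another one. Its elements are lifts of diffeomorphisms of compact manifolds. So they have bounded derivatives and preserve the strong and weak foliations. Let $\mathcal C_0\supset\Gamma$ be the subgroup of elements that commute with $\iota$.

We use the following remark twice. A homeomorphism that commutes with the flow, preserves the strong foliations and fixes every orbit is a time shift $\phi_s$. Indeed, its displacement is constant along the orbits and along both strong foliations.

\begin{lem}\label{lift}
Every self-correspondence of $SN$ is the projection of the graph of an element of $\mathcal C$. Moreover, $\mathcal C=\mathcal C_0\cdot\{\phi_s\}_{s\in\R}$.
\end{lem}

\begin{proof}
A pair of coverings lifts to a diffeomorphism $g$ of the universal cover of $SN$, which commutes with the flow and commensurates the deck group. If $\dim N\geq3$, this cover is $S\tilde N$.

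If $\dim N=2$, we must check that $g$ normalizes the group of deck transformations over $S\tilde N$. Let $\zeta$ be its generator. The orbit space is a strip $\{a<b<a+1\}$, on which $\zeta$ adds $1$ to both coordinates. The map $g$ preserves this strip and acts on it by $(a,b)\mapsto(g^-a,g^+b)$. So $g^+$ sends every interval of length one onto an interval of length one, and $g\zeta g^{-1}=\zeta^{\pm1}$ on the orbit space. By the remark, $g\zeta g^{-1}=\phi_s\zeta^{\pm1}$. Some positive power of the left side is a deck transformation. So some multiple of $s$ is a period of the whole flow on $SN$, and $s=0$.

An element $g\in\mathcal C$ acts on pairs of endpoints by a product of two homeomorphisms of $\partial$. They are equal, because their product preserves the complement of the diagonal. Hence $\iota g\iota$ and $g$ act in the same way on orbits, and $\iota g\iota=g\phi_s$ for some $s$. Then $g\phi_{s/2}$ commutes with $\iota$.
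\end{proof}

\begin{lem}\label{equi}
The group $\mathcal C_0$ is uniformly equicontinuous.
\end{lem}

\begin{proof}
Let $x\neq y$ lie on one strong unstable leaf. There is a unique vector $w\in W^s(x)$ whose backward endpoint is the forward endpoint of $y$. Define $\tau(x,y)$ by the condition $\iota w\in W^s(\phi_{\tau(x,y)}y)$. The function $\tau$ is continuous and invariant under $\mathcal C_0$, and
$$\tau(\phi_tx,\phi_ty)=\tau(x,y)-2t.$$
By cocompactness, $\tau$ is bounded on the pairs at leafwise distance one. So, up to a bounded error, $\tau(x,y)/2$ is the time at which $\phi_tx$ and $\phi_ty$ reach leafwise distance one. It follows that $\tau(x,y)$ is large if and only if $x$ and $y$ are close in their leaf, uniformly. Thus $\mathcal C_0$ is uniformly equicontinuous along $W^u$. The flip gives the same along $W^s$, and $\mathcal C_0$ commutes with the flow. The local product structure gives the result.
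\end{proof}

\begin{Prop}\label{Lie}
The closure $G$ of $\mathcal C_0$ for locally uniform convergence is a Lie group. It contains $\Gamma$ as a cocompact lattice, and it has no non-trivial compact normal subgroup.
\end{Prop}

\begin{proof}
By Lemma \ref{equi} and the Arzel\`a--Ascoli theorem, $G$ is a locally compact group acting properly on $S\tilde N$. Since $\Gamma$ acts cocompactly, it is a cocompact lattice in $G$. By Proposition \ref{apriori}, the elements of $G$ are smooth. A locally compact group acting effectively on a connected manifold by $C^1$ diffeomorphisms is a Lie group \cite[\S5.2]{MZ}.

The elements of a compact normal subgroup move points by a bounded amount, because $\Gamma$ acts cocompactly. Two distinct oriented geodesics do not stay at bounded distance, so these elements fix every orbit. They are therefore time shifts commuting with $\iota$, hence trivial.
\end{proof}

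\subsection{Proof of Theorem \ref{D}}

Suppose first that $G$ is discrete. Then $\Gamma$ has finite index in $\mathcal C_0$. By Theorem \ref{C} and Lemma \ref{lift}, the image of a smooth joining is a product of blocks. Up to time shifts, each block is the projection of a set $\{(x,g_2x,\dots,g_kx):x\in S\tilde N\}$ with $g_j\in\mathcal C_0$, and this projection depends only on the cosets $\Gamma g_j$. So there are finitely many images for each $r$. By Lemma \ref{lift} there are also finitely many classes of self-correspondences.

Suppose now that $G$ is not discrete. It contains $\Gamma$ cocompactly, so it is a non-amenable hyperbolic locally compact group. By \cite[Proposition 5.10]{CCMT}, the quotient of such a group by its maximal compact normal subgroup is either totally disconnected or a virtually connected simple adjoint Lie group of rank one. By Proposition \ref{Lie}, $G$ is therefore an open subgroup of the isometry group of a rank one symmetric space $\mathbb X$ of non-compact type.

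The $\Gamma$-equivariant homeomorphism $\partial\to\partial\mathbb X$ is equivariant under $\mathcal C_0$. Indeed, on both spheres, $g\in\mathcal C_0$ sends the attracting fixed point of $\gamma\in\Gamma$ to that of $g\gamma g^{-1}$, and such points are dense. By continuity the homeomorphism is $G$-equivariant.

The identity component $G^0$ is transitive on pairs of distinct points of $\partial$. The stabilizer of a pair is the product of a compact group and $\R$. It translates the corresponding orbit in $S\tilde N$ through a continuous homomorphism to $\R$. This homomorphism is a constant multiple of the signed translation length in $\mathbb X$, and by transitivity the constant does not depend on the pair. So $N$ and $\Gamma\backslash\mathbb X$ have proportional marked length spectra.

A closed negatively curved manifold with the marked length spectrum of a negatively curved locally symmetric space is isometric to it. This is due to Otal and Croke \cite{Ot,Cr} in dimension two, and to Hamenst\"adt \cite{Ham}, using \cite{BCG}, in higher dimensions. So $N$ is locally symmetric. The commensurator of $\Gamma$ contains $\mathcal C_0$, which is dense in $G$. By Margulis' criterion \cite[Chapter IX]{Mar}, $\Gamma$ is arithmetic.

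Conversely, let $N$ be arithmetic and locally symmetric. Then $\Gamma$ has infinite index in its commensurator in the isometry group. Each double coset $\Gamma g\Gamma$ in the commensurator is a finite union of cosets, so there are infinitely many double cosets. Each of them defines a self-correspondence. If $g$ and $g'$ define equivalent ones, Baire's theorem gives $\gamma,\gamma'\in\Gamma$ and $s\in\R$ with $g'\phi_s=\gamma g\gamma'$ on an open subset of $S\tilde N$. The isometries $g'$ and $\gamma g\gamma'$ then agree on an open subset of $\partial$, so they are equal. Hence there are infinitely many inequivalent self-correspondences. \qed

\end{document}
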